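\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Blow-up of smooth solutions for the damped semilinear\\ wave equation in dimension six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of real solutions to the wave equation with the monotone damping $|\partial_tu|^{p-1}\partial_tu$. Global finite energy solutions have been known since the work of Lions and Strauss, and in one space dimension an invariant domain keeps the velocity bounded. Whether smooth data always give smooth solutions has remained open.

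We show that they do not. In every dimension $n\ge6$ and for every large $p$, there are smooth, compactly supported data of arbitrarily small energy for which the velocity becomes unbounded in finite time. The proof reduces the evolution in a light cone to a discrete-time system. At each step the damping emits a short wave, which focuses into a smaller copy of the wave that produced it. We also prove that the blow-up is stable within a symmetry class, and we construct a discretely self-similar solution.
\end{abstract}

\noindent\textbf{Keywords:} Damped wave equation, monotone damping, $L^\infty$ estimates, finite time blow-up, discrete self-similarity.

\section{Introduction}

We consider real solutions of
\begin{equation}\label{DWE}
\partial_{tt}u-\Delta u+2k(x)\,g(\partial_tu)=0,\qquad x\in\Omega,\quad t\ge0,
\end{equation}
where $\Omega\subseteq\R^n$ is open, with the conditions
\begin{equation}\label{data}
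(u,\partial_tu)(0,\cdot)=(u_0,u_1),\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
The coefficient $k$ is assumed to satisfy
\begin{equation}\label{hyp-k}
k\in L^\infty(\Omega),\qquad k\ge0,\qquad k\equiv\bar k>0\ \text{ near some point }x_0\in\Omega,
\end{equation}
and the damping law is
\begin{equation}\label{hyp-g}
g(J)=\kappa J+g_0(J),\qquad g_0(J)=|J|^{p-1}J,\qquad \kappa\ge0,\quad p>1 .
\end{equation}
The model case is $\partial_{tt}u-\Delta u+|\partial_tu|^{p-1}\partial_tu=0$ in $\R^n$. By a \emph{finite energy solution} we mean a distributional solution with
\[
u\in C([0,\infty);H^1_0(\Omega))\cap C^1([0,\infty);L^2(\Omega)),\qquad k|\partial_tu|^{p+1}\in L^1((0,\infty)\times\Omega).
\]
Since $g$ is increasing, such a solution exists and is unique \cite{LS,Haraux87}.

\smallskip
For $n=1$, the sign of the damping confines the Riemann invariants to a square determined by the data, so $\partial_tu$ and $\partial_xu$ stay bounded. This invariant domain is the basis of the $L^\infty$ decay estimate of Amadori, Aqel and Dal Santo \cite{AAD}; see \cite{Haraux09,CMP,CKMM} for the related $L^p$ theory. For $n\ge2$, focusing rules out a bound in terms of the $L^\infty$ norm of the data even when $k=0$. However, free waves with smooth data remain smooth, and one may ask whether the same is true for \eqref{DWE}.

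This is the regularity problem left by Lions and Strauss \cite{LS}. In the model case their method gives global well-posedness in $H^m\times H^{m-1}$ for $1\le m\le2$, for all $n$ and $p$. It stops there because the twice differentiated equation is no longer dissipative. The scaling exponent is
\[
m_c=\frac n2+1-\frac1{p-1},
\]
and the problem is supercritical when $m_c>2$. For radial data in $\R^3$, global regularity was proved by Todorova, U\u{g}urlu and Yordanov \cite{TUY} for $p=3$, and by Wakasa and Yordanov \cite{WY} for all $p\ge3$. The latter work uses the one-dimensional maximum principle and records the general supercritical problem as open. Joly, M\'etivier and Rauch \cite{JMR95,JMR00} showed that the damping can even absorb oscillations and singularities at a focal point.

For conservative defocusing equations, supercritical blow-up is now known; see \cite{Tao-wave} for wave systems, \cite{MRRS} for the Schr\"odinger equation, \cite{SWZ1} for complex waves, and \cite{CIP,SWZ2} for real waves. These results do not cover \eqref{DWE}, whose flow is a contraction in the energy norm. To our knowledge, no singularity arising from smooth data was known for \eqref{DWE}, in any dimension or for any power.

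\smallskip
In this paper we construct such singularities. Let us describe the mechanism informally. In a backward light cone of $\R^{1+6}$ we choose a free wave $\Psi=\ee^t\Phi(x)$ whose maximum and minimum are attained on two three-dimensional manifolds, lying on the boundary of the cone. For large $p$ the damping is negligible away from these manifolds. Near them it acts as a source, and emits a wave of wavelength about $1/p$. We adjust the amplitude so that the velocity of the new wave has relative size $p^{-3/2}$, which is too small to affect the $p$-th power in the source. The new wave then converges to the vertex along a three-parameter family of rays, and gains a factor $p^{3/2}$. On arrival its velocity is close to $-b\,\Psi(qt,qx)$, with $b$ of order one and $q$ of order $p$.

After rescaling, the evolution therefore becomes an iteration
\begin{equation}\label{iteration}
(U_{j+1},\lambda_{j+1},\epsilon_{j+1})=\PP(U_j,\lambda_j,\epsilon_j),
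\end{equation}
where $U_j$ is the normalized Cauchy datum at the $j$-th scale and $\lambda_j,\epsilon_j$ are the normalized damping coefficients. The map $\PP$ preserves a neighbourhood of the data of $\Psi$. The amplitude is unstable, and is selected by a shooting argument.

The idea of producing blow-up from a configuration that reproduces itself at smaller scales is taken from Tao \cite{Tao-NS}. The symmetry of $\Phi$ comes from Cartan's isoparametric quartic on $S^5$ \cite{Cartan,Nomizu}; reductions by isoparametric functions are familiar in elliptic problems \cite{HP}.

\medskip
Our main result is the following.

\begin{theorem}\label{main}
There exists $p_0$ with the following property. Let $n\ge6$, let $p\ge p_0$ be real, and assume \eqref{hyp-k}, \eqref{hyp-g}. For every sufficiently small $T>0$ there are $u_0,u_1\in C_c^\infty(B(x_0,4T))$ such that the finite energy solution of \eqref{DWE}--\eqref{data} is of class $C^2$ in the cone $\{|x-x_0|<T-t,\ t\ge0\}$ and satisfies
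\begin{gather}
0<\limsup_{t\uparrow T}\ (T-t)^{\frac1{p-1}}\,\|\partial_tu(t)\|_{L^\infty(B(x_0,T-t))}<\infty,\label{rate}\\
\limsup_{t\uparrow T}\ \|\partial_tu(t)\|_{H^3(B(x_0,2T))}=\infty.\label{H3}
\end{gather}
As $T\to0$, the data tend to zero in $H^m\times H^{m-1}$ for every $1\le m<m_c$.
\end{theorem}

The second theorem involves a linear space $\Sy$ of symmetric functions on $\R^6$, defined in Subsection~\ref{sub:sym}.

\begin{theorem}\label{second}
Let $\Omega=\R^6$, $2k\equiv1$, $\kappa=0$ and $p\ge p_0$.
\begin{itemize}
\item[(i)] There is a nonempty open subset of $(H^{11}\cap\Sy)\times(H^{10}\cap\Sy)$, independent of $p$, such that for all data in this set \eqref{rate} and \eqref{H3} hold with $x_0=0$ and some $T>0$.
\item[(ii)] There are $q\in[3p/4,5p/4]$ and a $C^2$ solution of \eqref{DWE} in $\{|x|\le-t,\ t<0\}$ such that
\[
\partial_tu(t/q,x/q)=-q^{\frac1{p-1}}\,\partial_tu(t,x),\qquad \partial_tu\not\equiv0 .
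\]
\end{itemize}
\end{theorem}

\begin{remark}
Some comments on these statements are in order.

\smallskip
\textbf{(i)} By \eqref{H3}, global well-posedness in $H^m\times H^{m-1}$ fails for every $m\ge4$. When $p$ is an odd integer the nonlinearity is a polynomial, so the singularity is not caused by a lack of smoothness of $g$.

\smallskip
\textbf{(ii)} For $\kappa>0$ and $k$ constant, we have $g\in C^1$, $g(0)=0$ and $g'>0$, as in \cite{AAD}. Thus the a priori $L^\infty$ bound used there has no counterpart for $n\ge6$, however smooth the data are. Localized damping is also covered by \eqref{hyp-k}.

\smallskip
\textbf{(iii)} The finite energy solution continues to exist after the time $T$. We describe it only inside the cone, and do not claim that $T$ is its first singular time in all of $\Omega$.

\smallskip
\textbf{(iv)} We do not compute $p_0$, and we do not treat $n\le5$. The construction needs extremal manifolds of dimension greater than two. It also needs both signs, since a radial free wave attains its extrema in a cone on the axis.
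\end{remark}

Section~\ref{sec:prelim} introduces the symmetry class and the wave $\Psi$. In Section~\ref{sec:approx} we construct approximate solutions for one step of the cascade. Section~\ref{sec:map} passes to exact solutions and defines the map $\PP$. In Section~\ref{sec:blowup} we study its orbits and prove the two theorems.

\section{Preliminaries}\label{sec:prelim}

Until Subsection~\ref{sub:proofs} we work in $\R^6$. We write $r=|x|$, $B_R=B(0,R)$ and $\Box=\partial_{tt}-\Delta$. The Legendre polynomials are denoted by $P_j$, and the modified Bessel functions by $I_\nu$, $K_\nu$; their classical properties used below can be found in \cite{Watson}.

\subsection{A class of symmetric functions}\label{sub:sym}

Identify $x\in\R^6$ with $z\in\mathbb{C}^3$, and set
\[
S=z_1^2+z_2^2+z_3^2,\qquad Q(x)=|z|^4-2|S|^2,\qquad c(x)=\frac{Q(x)}{r^4}\in[-1,1].
\]
We denote by $\Sy$ the space of functions of the form $F(r,c(x))$, with $F$ odd in its second variable. A function of $(r,c)$ is determined by its restriction to the plane
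\begin{equation}\label{plane}
z=r\bigl(\cos(\tfrac\pi4-\varphi),\,i\sin(\tfrac\pi4-\varphi),\,0\bigr),\qquad\text{on which}\quad c=\cos4\varphi .
\end{equation}
We also define
\[
\phi_j(r)=(2j+1)\,r^{-2}I_{4j+2}(r)\ge0,\qquad j\ge0 .
\]

\begin{lemma}\label{lem:sym}
\begin{itemize}
\item[(i)] $P_j(c)$ is a spherical harmonic of degree $4j$ on $S^5$, and $c$ is uniformly distributed: $\int_{S^5}F(c)\,d\theta=\frac{\pi^3}2\int_{-1}^1F(s)\,ds$.
\item[(ii)] The space $\Sy$ is preserved by dilations, by composition with odd functions, and by multiplication by functions of $(r,|c|)$. The space $\Sy\cap L^2$ is closed, and is preserved by bounded radial Fourier multipliers. A $C^1$ function in $\Sy$ vanishes at the origin together with its gradient.
\item[(iii)] For bounded $F$,
\begin{equation}\label{FH}
\int_{S^5}\ee^{x\cdot\theta}F(c(\theta))\,d\theta=8\sum_{j\ge0}\phi_j(r)P_j(c(x))\int_{S^5}F(c)P_j(c)\,d\theta ,
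\end{equation}
and
\begin{equation}\label{FH-bound}
\Bigl|\int_{S^5}\ee^{x\cdot\theta}F(c(\theta))\,d\theta\Bigr|\le C\,\frac{\ee^r}{(1+r)^{3/2}}\int_{-1}^1|F(s)|\,ds .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
From $\partial_{z_i}Q=2r^2\bar z_i-4z_i\bar S$ we get $\Delta Q=0$ and $|\nabla Q|^2=16r^6$. Hence, on the sphere, $\Delta_{S^5}c=-32c$ and $|\nabla_{S^5}c|^2=16(1-c^2)$, so that
\[
\Delta_{S^5}F(c)=16\bigl[(1-c^2)F''(c)-2cF'(c)\bigr].
\]
Therefore $\Delta_{S^5}P_j(c)=-4j(4j+4)P_j(c)$. In particular $P_j(c)$ has mean zero for $j\ge1$, which identifies the distribution of $c$. This proves (i).

The first assertion in (ii) is clear. By (i), $\Sy\cap L^2$ is the closed span of the functions $f(r)P_j(c)$ with $j$ odd. For a fixed spherical harmonic $Y$, the Fourier transform preserves the functions of the form $f(r)Y(x/r)$ \cite[Chapter IV]{SW}, and so do radial multipliers. Finally, functions in $\Sy$ are even in $x$ and have zero spherical means.

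For a spherical harmonic $Y$ of degree $l$, the Funk--Hecke formula reads
\[
\int_{S^5}\ee^{x\cdot\theta}Y(\theta)\,d\theta=(2\pi)^3r^{-2}I_{l+2}(r)Y(x/r).
\]
Expanding $F$ in Legendre polynomials gives \eqref{FH}. The recurrence relations for $I_\nu$ yield
\begin{equation}\label{telescope}
4r\phi_j=I_{4j+1}-I_{4j+3},\qquad (4r\phi_j)'=\tfrac12(I_{4j}-I_{4j+4}).
\end{equation}
Summing over $j$, we obtain
\begin{equation}\label{sum-phi}
\sum_{j\ge0}\phi_j(r)=\frac1{8r}\int_0^rI_0(s)\,ds\le C\ee^r(1+r)^{-3/2}.
\end{equation}
Since $|P_j|\le1$ on $[-1,1]$, \eqref{FH-bound} follows.
\end{proof}

\subsection{The profile}

Define
\[
\Phi(x)=\sum_{j\text{ odd}}\phi_j(r)P_j(c(x)),\qquad E(r)=\sum_{j\text{ odd}}\phi_j(r).
\]
Each term of $\Phi$ solves $\Delta\Phi=\Phi$, and the series converges locally uniformly. Thus $\Phi\in\Sy$ is a smooth solution of the same equation. Moreover $|\Phi|\le E(r)$, and for $r>0$ equality holds only when $|c|=1$.

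\begin{proposition}\label{prop:profile}
The function $\ee^{-r}E(r)$ tends to zero at infinity. It attains its maximum $m_*>0$ at a unique point $r_*>0$, where its second derivative is negative.
\end{proposition}

\begin{proof}
The decay follows from \eqref{sum-phi}. The generating function of the $I_\nu$ gives $\cosh(r/\sqrt2)=I_0-2I_4+2I_8-\cdots$. By \eqref{telescope}, $(4rE)'=\frac14\bigl(I_0(r)-\cosh(r/\sqrt2)\bigr)$. Hence
\[
E(r)=\frac1{16}\sum_{i\ge0}a_i\frac{r^{2i}}{(2i)!},\qquad a_i=\frac{\alpha_i-2^{-i}}{2i+1},\qquad \alpha_i=4^{-i}\binom{2i}{i}.
\]
We have $a_0=a_1=0<a_2=\frac1{40}<a_3=\frac3{112}$. Since $\alpha_{i+1}=\frac{2i+1}{2i+2}\alpha_i$, the inequality $a_{i+1}<a_i$ is equivalent to
\[
2^i\alpha_i>\frac{(2i+5)(i+1)}{6i+5}.
\]
The right side is at most $(2i+5)/5$. For $i=3$ we have $2^i\alpha_i=5/2>11/5$. When $i\ge3$ is increased by one, $2^i\alpha_i$ is multiplied by at least $7/4$, and $2i+5$ by at most $13/11$. Thus $a_{i+1}<a_i$ for all $i\ge3$.

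It follows that
\[
r^{-5}(E''-E)=\frac1{16}\sum_{i\ge1}(a_{i+1}-a_i)\frac{r^{2i-5}}{(2i)!}
\]
decreases strictly from $+\infty$ to $-\infty$. The function $y=\ee^r(E'-E)$ satisfies $y(0)=0$ and $y'=\ee^r(E''-E)$. So $y'$ is first positive and then negative. As $(\ee^{-r}E)'=\ee^{-2r}y$ takes negative values, $y$ has exactly one positive zero $r_*$, and $y'(r_*)<0$.
\end{proof}

We set
\[
\Psi(t,x)=m_*^{-1}\ee^t\Phi(x),\qquad \tau=t+|x|,\qquad \KK=\{\tau\le0\}.
\]
Then $\Box\Psi=0$ and $\partial_t\Psi=\Psi$. In the cone $\KK$ we have $|\Psi|\le1$, with equality only on the two manifolds
\[
\Gamma_\pm=\{t=-r_*,\ r=r_*,\ c=\pm1\}.
\]
Since $E$ is increasing, $|\Psi|\le m_*^{-1}\ee^tE(|t|)$ in $\KK$. We can therefore fix $R\ge r_*+2$ such that
\begin{equation}\label{R}
|\Psi|\le1/4\qquad\text{in }\KK\cap\{t\le-R\}.
\end{equation}

\subsection{Solutions in a cone}

Rescaling \eqref{DWE} near $x_0$ leads to the equation
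\begin{equation}\label{norm-eq}
\Box u+\epsilon\,\partial_tu+\lambda\,g_0(\partial_tu)=0,\qquad \lambda>0,\quad\epsilon\ge0 .
\end{equation}
We use the standard local theory \cite{Sogge} in the following form. Let $p\ge13$. Data in $H^{11}(B_R)\times H^{10}(B_R)$ at time $-R$ determine a unique $C^2$ solution in a truncated cone $\KK\cap\{-R\le t\le t_1\}$. It can be continued to any $t_1<0$ as long as the $H^{11}\times H^{10}$ norm on the slices $B_{|t|}$ stays bounded. By Lemma~\ref{lem:sym}(ii), the Picard iterates, and hence the solution, belong to $\Sy$ if the data do. We also use the energy inequality
\begin{equation}\label{energy}
\|\nabla_{t,x}v(t)\|_{L^2(B_{|t|})}\le\|\nabla_{t,x}v(-R)\|_{L^2(B_R)}+\int_{-R}^t\|\Box v(s)\|_{L^2(B_{|s|})}\,ds .
\end{equation}

The next lemma holds in any dimension.

\begin{lemma}\label{lem:unique}
Consider a backward light cone whose base, at $t=0$, lies in $\Omega$, and on which $k\equiv\bar k$. Let $\tilde u$ solve \eqref{DWE} and be $C^2$ on the closed cone. If a finite energy solution $u$ has the same data on the base, then $u=\tilde u$ in the cone.
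\end{lemma}

\begin{proof}
The difference $v=u-\tilde u$ solves $\Box v=-G$, where $G=2\bar k\,(g(\partial_tu)-g(\partial_t\tilde u))$. We have $G\in L^{(p+1)/p}$, $\partial_tv\in L^{p+1}$ and $G\,\partial_tv\ge0$. Mollify in $x$, apply the energy identity in a slightly smaller cone, and pass to the limit. The energy of $v$ on each slice is then at most $-\iint G\,\partial_tv\le0$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Let $\mathcal H$ be the space of pairs in $H^{11}(B_R)\times H^{10}(B_R)$ with both components in $\Sy$. Set
\[
U_*=(\Psi,\partial_t\Psi)(-R,\cdot),\qquad \BB=\{U\in\mathcal H:\ \|U-U_*\|_{\mathcal H}\le\eta\},
\]
where $\eta>0$ is fixed below. In this section we construct an approximate solution of \eqref{norm-eq} with data $U\in\BB$ (Subsection~\ref{sub:constr}). We then prove a linear estimate (Subsection~\ref{sub:linear}) and use it to describe the approximation (Subsection~\ref{sub:prop}).

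From now on $p$ is large. The constants $C$ do not depend on $p$, $U$, $\lambda$, $\epsilon$. We write
\[
D=p^{-1}(\partial_t,\nabla_x),\qquad \xi=p\tau .
\]
The notation $F\preceq\rho$ means that $F$ is smooth and that $|D^\beta F|\le C_\beta\,\rho$ for every multi-index $\beta$. For $\delta>0$ we introduce the sets
\[
V_\delta=\{x:\ |r-r_*|\le\delta,\ 1-|c|\le\delta\},\qquad N_\delta=\{(t,x):\ |\tau|\le\delta,\ x\in V_\delta\}.
\]

\subsection{Construction}\label{sub:constr}

\textbf{Step 1: the free wave.} Let $\Ext$ be an extension operator from $B_R$ to $\R^6$, bounded on $H^j$ for $0\le j\le11$. We take it to be a higher order reflection in $r$ followed by a radial cutoff, so that it preserves $\Sy$. Let $\Pi$ be the Fourier projection onto frequencies of modulus at most $p^{1/2}$. Define $\bar u$ by requiring that $\bar u-\Psi$ be the free wave with data $\Pi\Ext(U-U_*)$ at $t=-R$, and set $\bar J=\partial_t\bar u$.

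Then $\bar u(t)\in\Sy$. The embedding $H^4\subset L^\infty$ gives
\begin{equation}\label{ubar}
|\partial^\beta_{t,x}(\bar u-\Psi)|\le C_\beta\,\eta\,p^{(|\beta|-4)_+/2},\qquad -R\le t\le0 .
\end{equation}

\begin{lemma}\label{lem:local}
There are $\delta,\gamma,\eta_0>0$, with $4\delta<\min\{1,r_*\}$, such that the following holds for $\eta\le\eta_0$ and $U\in\BB$.
\begin{itemize}
\item[(i)] In $N_{2\delta}$ the function $\bar J$ has the sign of $c$, and $\frac12\le|\bar J|\le2$. Moreover $\ell=\log|\bar J|$ satisfies $\frac34\le\partial_t\ell\le\frac54$.
\item[(ii)] The function $h(x)=|\bar J(-r,x)|$ attains its maximum $M$ over $V_{2\delta}$ on a set $\{r=r_0,\ |c|=1\}$, where $|r_0-r_*|+|M-1|\le C\eta$. With $d^2=(r-r_0)^2+1-|c|$, we have
\begin{equation}\label{gauss}
M\ee^{-d^2/\gamma}\le h\le M\ee^{-\gamma d^2}\qquad\text{in }V_{2\delta}.
\end{equation}
\item[(iii)] If $\omega$ is the value of $\partial_t\ell$ at $\tau=d=0$, then $|\partial_t\ell-\omega|\le C(|\tau|+d)$ in $N_{2\delta}$.
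\end{itemize}
\end{lemma}

\begin{proof}
Statement (i) follows from \eqref{ubar} and $\partial_t\Psi=\Psi$. By oddness in $c$, it suffices to prove (ii) and (iii) for $c>0$. We restrict to the plane \eqref{plane}, where $1-c$ is comparable to $\varphi^2$ for small $\varphi$.

The function $\log(\ee^{-r}\Phi/m_*)$ is even in $\varphi$ and has a critical point at $(r,\varphi)=(r_*,0)$. Its Hessian there is diagonal. It is negative definite by Proposition~\ref{prop:profile} and because
\[
\partial_\varphi^2P_j(\cos4\varphi)\big|_{\varphi=0}=-8j(j+1).
\]
By \eqref{ubar}, $\log h$ is an even function of $\varphi$ which differs from the previous one by at most $C\eta$ in $C^2$. For $\delta$ small, and then $\eta_0$ small, it is uniformly concave, with a critical point $(r_0,0)$ at distance at most $C\eta$ from $(r_*,0)$. Taylor's formula gives (ii). Since $\partial_t\ell$ is uniformly Lipschitz in $(t,r,\varphi)$, (iii) follows.
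\end{proof}

We now fix the remaining parameters. Choose $\mu\in(0,1/8)$ such that $|\Psi|\le1-3\mu$ in $\KK\setminus N_\delta$. Then choose $\eta\le\eta_0$ so small that, for all $U\in\BB$,
\begin{equation}\label{eta}
|r_0-r_*|\le\delta/2,\qquad |M-1|\le\mu/4,\qquad |\bar J-\Psi|\le\mu\quad\text{for }-R\le t\le0 .
\end{equation}
These choices do not depend on $p$.

\medskip
\textbf{Step 2: the source and its strength.} Fix smooth cutoffs with values in $[0,1]$ as follows:
\begin{itemize}
\item $\chi_1(x)$ is a function of $(r,|c|)$, equal to $1$ on $V_\delta$ and supported in $V_{2\delta}$;
\item $\chi_2$ is equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$;
\item $\zeta$ is equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.
\end{itemize}
Put $\chi=\chi_1(x)\chi_2(\tau)\zeta(\xi)$, so that $\chi=1$ on $\KK\cap N_\delta$. Define
\[
q=\omega p,\qquad f=\chi_1\sgn(c)\,h^p,\qquad \II=\int_{\R^6}|y|^{-5/2}|f(y)|\,dy .
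\]
By \eqref{gauss} and the uniform distribution of $c$,
\begin{equation}\label{I}
C^{-1}M^pp^{-3/2}\le\II\le CM^pp^{-3/2},\qquad \int|y|^{-5/2}|f|\,(1-|c|)\,dy\le \frac{C\,\II}p .
\end{equation}
With $C_*=(2\pi)^{-3}\sqrt{\pi/2}$, we set
\begin{equation}\label{Lambda}
\Lambda(U)=8C_*m_*\,q^{5/2}\II,\qquad b=\lambda\Lambda(U),\qquad\text{so that}\quad C^{-1}pM^p\le\Lambda(U)\le CpM^p .
\end{equation}
The admissible parameters form the set
\[
\DD=\bigl\{(U,\lambda,\epsilon):\ U\in\BB,\ \ \tfrac12\le b\le2,\ \ 0\le\epsilon\le p^{-5}\bigr\}.
\]
In the rest of this section $(U,\lambda,\epsilon)\in\DD$. Then $\lambda M^p\le C/p$. Since $M\ge1-\mu/4$, the nonlinearity is exponentially small when $|J|\le1-\mu/2$. In particular,
\begin{equation}\label{small}
\lambda\,|g_0^{(i)}(J)|\le Cp^{-5}\qquad\text{for }|J|\le1-\mu/2,\quad 0\le i\le11 .
\end{equation}

\medskip
\textbf{Step 3: the emitted wave.} Let $\Box^{-1}$ be the retarded solution operator, with zero data at $t=-\infty$. Starting from $w_0=0$, define
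\[
F_i=\lambda\chi\,g_0(\bar J+\partial_tw_i),\qquad w_{i+1}=-\Box^{-1}F_i,\qquad 0\le i\le8 .
\]
The approximate solution is
\[
u_a=\bar u+w,\qquad w=w_8,\qquad J_a=\partial_tu_a .
\]
Since $\chi$ is supported in $\{t>-r_*-1\}$, the function $w$ vanishes near $t=-R$.

\subsection{A pointwise estimate for the linear equation}\label{sub:linear}

We measure sources and solutions by the weights
\[
\GG=\ee^{2\xi/3}\,\mathbf 1_{\{\xi\le1\}}\,\Theta(x),\qquad \Theta=\ee^{-\gamma pd^2/2}\,\mathbf 1_{V_{2\delta}},\qquad \WW=\frac{\ee^{\xi/2}}{(1+pr)^{3/2}} .
\]
Notice that $\WW\le Cp^{-3/2}$ on the support of $\GG$. For $\operatorname{Re}\sigma>0$, the kernel of $(\sigma^2-\Delta)^{-1}$ on $\R^6$ is
\[
G_\sigma(x)=(2\pi)^{-3}\sigma^2r^{-2}K_2(\sigma r).
\]
It is the Laplace transform in time of the retarded fundamental solution.

\begin{lemma}\label{lem:linear}
If $F\preceq\GG$, then $\Box^{-1}F\preceq\WW$ on $\R\times B_R$.
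\end{lemma}

\begin{proof}
Since $D$ commutes with $\Box^{-1}$, it is enough to bound $|\Box^{-1}F|$. Let $\sigma=p/2+i\nu$ and $\hat F(\sigma,x)=\int\ee^{-\sigma t}F\,dt$. Integrating by parts four times in $t$, we get
\[
|\hat F(\sigma,x)|\le Cp^{-1}|\sigma/p|^{-4}\,\ee^{pr/2}\,\Theta(x).
\]
For $\operatorname{Re}s>0$ one has $|K_2(s)|\le C(|s|^{-2}+|s|^{-1/2})\ee^{-\operatorname{Re}s}$. For real $s>0$ the opposite inequality holds with another constant. Hence $|G_\sigma|\le C|\sigma/p|^{3/2}G_{p/2}$, and Laplace inversion gives
\begin{equation}\label{majorant}
|\Box^{-1}F(t,x)|\le\frac{\ee^{pt/2}}{2\pi}\int_\R|G_\sigma*\hat F(\sigma,\cdot)|\,d\nu\le C\ee^{pt/2}\int G_{p/2}(x-y)\,\ee^{p|y|/2}\,\Theta(y)\,dy .
\end{equation}
We show that the last integral is at most $C\ee^{pr/2}(1+pr)^{-3/2}$. Write $y=r'\theta$, where $|r'-r_*|\le2\delta<r_*/2$.

\smallskip
$\bullet$ Let $r_*/4\le r\le R$. The Green function of the radial problem is
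\[
\int_{S^5}G_{p/2}(x-r'\theta)\,d\theta=(rr')^{-2}\,I_2\bigl(\tfrac p2\min\{r,r'\}\bigr)\,K_2\bigl(\tfrac p2\max\{r,r'\}\bigr)\le\frac Cp\,\ee^{-p|r-r'|/2}.
\]
Using $\Theta\le\ee^{-\gamma p(r'-r_0)^2/2}$ and integrating in $r'$, we obtain the bound $Cp^{-3/2}\ee^{pr/2}$.

\smallskip
$\bullet$ Let $r\le r_*/4$. Then $|x-y|\ge r_*/4$ and $|x-y|\ge r'-x\cdot\theta$. Therefore
\[
G_{p/2}(x-y)\,\ee^{p|y|/2}\le Cp^{3/2}\,\ee^{p\,x\cdot\theta/2}.
\]
Integration in $r'$ contributes a factor $Cp^{-1/2}$. By \eqref{FH-bound}, integration in $\theta$ gives
\[
\int_{S^5}\ee^{p\,x\cdot\theta/2}\,\ee^{-\gamma p(1-|c(\theta)|)/2}\,d\theta\le\frac Cp\,\frac{\ee^{pr/2}}{(1+pr)^{3/2}} .
\]
The powers of $p$ cancel, and the proof is complete.
\end{proof}

\subsection{Basic properties}\label{sub:prop}

We first compare $F_0$ with a source which, inside the cone, is exactly exponential in time.

\begin{lemma}\label{lem:source}
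Let $\tilde F=\lambda\,\zeta(\xi)\,\ee^{q\tau}f(x)$. Then
\[
\tilde F\preceq p^{-1}\GG,\qquad F_0-\tilde F\preceq p^{-3/2}\GG .
\]
\end{lemma}

\begin{proof}
By \eqref{ubar} and the chain rule, $|\partial^\beta\ell|\le C_\beta p^{(|\beta|-3)_+/2}$ in $N_{2\delta}$, and the same is true for $\log h$. Thus the $D$-derivatives of positive order of $p\log h$ are bounded on $V_{2\delta}$, as are those of $\xi$. Since $q\tau=\omega\xi$ and $\omega\ge3/4$, \eqref{gauss} gives
\[
\tilde F\preceq p^{-1}\,\ee^{3\xi/4-\gamma pd^2}\,\mathbf 1_{\{\xi\le1\}}\mathbf 1_{V_{2\delta}} .
\]
This proves the first bound. It also shows that $(1-\chi_2)\tilde F\preceq\ee^{-\delta p/12}\GG$, because $\xi\le-\delta p$ on the support of this function.

Next, $F_0=\chi_2\tilde F\,\ee^{p\varrho}$, where
\[
\varrho(t,x)=\ell(t,x)-\ell(-r,x)-\omega\tau=\int_0^\tau\bigl(\partial_t\ell(s-r,x)-\omega\bigr)\,ds .
\]
By Lemma~\ref{lem:local}(iii) and the bounds on $\partial^\beta\ell$,
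\[
|\varrho|\le C|\tau|(|\tau|+d),\qquad|\partial\varrho|\le C(|\tau|+d),\qquad|\partial^\beta\varrho|\le C_\beta p^{(|\beta|-2)/2}\quad(|\beta|\ge2).
\]
Hence $p\varrho\preceq p^{-1/2}(1+|\xi|+p^{1/2}d)^2$, and the $D$-derivatives of positive order of $p\varrho$ are bounded. By Lemma~\ref{lem:local}(i), $\omega\xi+sp\varrho\le\frac34\xi+C$ for $\xi\le1$ and $0\le s\le1$. Consequently
\[
F_0-\chi_2\tilde F=p\varrho\int_0^1\chi_2\tilde F\,\ee^{sp\varrho}\,ds\ \preceq\ p^{-3/2}(1+|\xi|+p^{1/2}d)^2\,\ee^{3\xi/4-\gamma pd^2}\,\mathbf 1_{\{\xi\le1\}}\mathbf 1_{V_{2\delta}} .
\]
The right side is at most $Cp^{-3/2}\GG$.
\end{proof}

Let $\KK_q=\KK\cap\{-R\le t\le-R/q\}$.

\begin{proposition}\label{prop:approx}
The approximate solution has the following properties.
\begin{itemize}
\item[(i)] $w\preceq p^{-1}\WW$ on $\R\times B_R$. In particular $J_a\preceq1$ on $\KK_q$.
\item[(ii)] For every fixed $R_1$ and $\beta$,
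\[
\bigl|\partial^\beta_{t,x}\bigl[q\,u_a(t/q,x/q)+b\,\Psi(t,x)\bigr]\bigr|\le C_{\beta,R_1}\,p^{-1/2}\qquad\text{in }\KK\cap\{t\ge-R_1\}.
\]
\item[(iii)] $|J_a|\le1-\mu$ in $\KK_q\setminus N_\delta$.
\item[(iv)] The residual $\mathcal R=\Box u_a+\epsilon J_a+\lambda g_0(J_a)$ satisfies $|D^\beta\mathcal R|\le Cp^{-5}$ in $\KK_q$, for $|\beta|\le10$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Proof of (i).} We claim that, with $F_{-1}=0$,
\begin{equation}\label{picard}
F_i-F_{i-1}\preceq p^{-1-i/2}\GG,\qquad w_{i+1}-w_i\preceq p^{-1-i/2}\WW,\qquad0\le i\le8 .
\end{equation}
The second bound follows from the first by Lemma~\ref{lem:linear}. The case $i=0$ follows from Lemma~\ref{lem:source}.

Suppose that \eqref{picard} holds for all indices less than $i$, and let $Z_i=p\,\partial_tw_i/\bar J$. On the support of $\chi$ we have $1/\bar J\preceq1$ and $\WW\le Cp^{-3/2}$. Since $p\,\partial_t=p^2D_t$, we get there
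\[
Z_i-Z_{i-1}\preceq p^{-i/2},\qquad Z_i,\ Z_{i-1}\preceq p^{-1/2}.
\]
Now
\begin{equation}\label{H}
F_i=F_0\,H(Z_i),\qquad H(Z)=(1+Z/p)^p,
\end{equation}
and every derivative of $H$ is bounded on $[-1,1]$ uniformly in $p$. Writing
\[
F_i-F_{i-1}=F_0\,(Z_i-Z_{i-1})\int_0^1H'\bigl(sZ_i+(1-s)Z_{i-1}\bigr)\,ds,
\]
we obtain \eqref{picard}. Summation gives (i).

\smallskip
\emph{Proof of (ii).} By Lemma~\ref{lem:sym}(ii), $\bar u$ and $\nabla_x\bar u$ vanish on $x=0$. Together with \eqref{ubar}, this shows that each derivative of $q\,\bar u(t/q,x/q)$ is $O(1/p)$ in the region considered. By \eqref{picard} and Lemmas~\ref{lem:linear} and \ref{lem:source},
\[
w+\Box^{-1}\tilde F\preceq p^{-3/2}\WW .
\]
This term contributes $O(p^{-1/2})$. It remains to compute $\Box^{-1}\tilde F$.

The past of a point of $\KK$ is contained in $\KK$, where $\zeta(\xi)=1$. Hence, in $\KK$,
\[
(\Box^{-1}\tilde F)(t/q,x/q)=\lambda\,\ee^t\,\Xi(x),\qquad \Xi(x)=\int G_q(x/q-y)\,\ee^{q|y|}f(y)\,dy .
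\]
For $|x|\le R_1+1$ and $y=|y|\theta\in V_{2\delta}$, the expansion $K_2(s)=\sqrt{\pi/(2s)}\,\ee^{-s}(1+O(1/s))$ gives
\[
G_q(x/q-y)\,\ee^{q|y|}=C_*\,q^{3/2}|y|^{-5/2}\,\ee^{x\cdot\theta}\,(1+O(1/p)).
\]
By \eqref{FH},
\[
\Xi(x)=8C_*q^{3/2}\Bigl[\sum_{j\ge0}\II_j\,\phi_j(r)P_j(c(x))+O(\II/p)\Bigr],\qquad \II_j=\int|y|^{-5/2}f\,P_j(c)\,dy .
\]
Since $f\in\Sy$, we have $\II_j=0$ for even $j$. For odd $j$ we use $|\sgn(c)P_j(c)-1|\le j^2(1-|c|)$ and \eqref{I}, and find $|\II_j-\II|\le Cj^2\II/p$. The series $\sum j^2\phi_j$ converges locally uniformly, so
\[
\Xi=8C_*q^{3/2}\II\,\bigl[\Phi+O(1/p)\bigr]\qquad\text{on }B_{R_1+1}.
\]
On this ball $\Delta\Xi=\Xi$ and $\Delta\Phi=\Phi$. By interior elliptic estimates, the expansion can be differentiated on $B_{R_1}$. Recalling \eqref{Lambda}, we conclude that $q\lambda\,\ee^t\Xi=b\Psi+O(1/p)$ with all derivatives. This proves (ii).

\smallskip
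\emph{Proof of (iii).} In $\KK$ we have $\xi\le0$ and $p|t|=pr+|\xi|$. So (i) gives
\[
|\partial_tw|\le C\WW\le C(1+p|t|)^{-3/2}.
\]
Fix $R_1>R$, independent of $p$, such that this is at most $\mu$ for $t\le-R_1/q$. For such $t$, \eqref{eta} gives $|J_a|\le|\Psi|+2\mu\le1-\mu$ outside $N_\delta$. For $-R_1/q\le t\le-R/q$ we use (ii) and \eqref{R}, and obtain $|J_a|\le b/4+Cp^{-1/2}\le1-\mu$.

\smallskip
\emph{Proof of (iv).} We have
\[
\mathcal R=(F_8-F_7)+\epsilon J_a+\lambda(1-\chi)g_0(J_a).
\]
The first two terms are bounded by \eqref{picard} and (i). The third vanishes on $\KK\cap N_\delta$. Elsewhere in $\KK_q$ it is bounded by means of (i), (iii) and \eqref{small}.
\end{proof}

\section{The iteration map}\label{sec:map}

We now correct the approximate solution. On the slices of $\KK_q$ we use the norm
\[
\|v\|_t=p^3\sum_{|\beta|\le10}\|D_x^\beta v(t)\|_{L^2(B_{|t|})}.
\]
It is equivalent to the $H^{10}$ norm of $v(t,\cdot/p)$ on a ball of radius $p|t|\ge1$. Hence
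\begin{equation}\label{sobolev}
|D_x^\beta v|\le C\|v\|_t\qquad\text{for }|\beta|\le6 .
\end{equation}

\begin{proposition}\label{prop:exact}
Let $(U,\lambda,\epsilon)\in\DD$. The solution $u$ of \eqref{norm-eq} with data $U$ at $t=-R$ exists on $\KK_q$, and $v=u-u_a$ satisfies
\begin{equation}\label{error}
Y(t):=\|v\|_t+\|\partial_tv\|_t+\|\nabla_xv\|_t\le Cp^{-2},\qquad-R\le t\le-R/q .
\end{equation}
In particular $|\partial_tu|\le C$ on $\KK_q$.
\end{proposition}

\begin{proof}
The equation for $v$ is
\[
\Box v=-\epsilon\,\partial_tv-\lambda\bigl[g_0(J_a+\partial_tv)-g_0(J_a)\bigr]-\mathcal R .
\]
By Proposition~\ref{prop:approx}(iv), $\|\mathcal R\|_t\le Cp^{-2}$. The data of $v$ are the restriction of $(1-\Pi)\Ext(U-U_*)$. Their $H^{j+1}\times H^j$ norm is at most $Cp^{-(10-j)/2}$ for $0\le j\le10$. Thus $Y(-R)\le Cp^{-2}$.

We claim that
\begin{equation}\label{lipschitz}
\bigl\|\lambda[g_0(J_a+\psi)-g_0(J_a)]\bigr\|_t\le C\|\psi\|_t\qquad\text{whenever }\|\psi\|_t\le p^{-3/2}.
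\end{equation}
On $\KK\cap N_\delta$, with the notation of \eqref{H}, the function on the left equals
\[
\frac{pF_0}{\bar J}\,\psi\int_0^1H'\Bigl(Z_8+s\,\frac{p\psi}{\bar J}\Bigr)\,ds .
\]
Here $pF_0/\bar J\preceq1$ and $Z_8\preceq p^{-1/2}$, and the argument of $H'$ lies in $[-1,1]$. Outside $N_\delta$ the function equals $\psi\int_0^1\lambda g_0'(J_a+s\psi)\,ds$. There $|J_a+s\psi|\le1-\mu/2$, so \eqref{small} applies.

In both regions, a derivative $D_x^\beta$ with $|\beta|\le10$ is therefore bounded by a finite sum of terms
\[
C\,p^{i-1}\,|D_x^{\beta_1}\psi|\cdots|D_x^{\beta_i}\psi|,\qquad i\ge1,\qquad|\beta_1|+\dots+|\beta_i|\le10 .
\]
At most one factor carries more than five derivatives. We estimate the factor of highest order in $L^2$, and the others by \eqref{sobolev}. Since $p\|\psi\|_t\le1$, this proves \eqref{lipschitz}.

As long as $Y\le p^{-3/2}$, we can apply \eqref{energy} to $D_x^\beta v$ and use \eqref{lipschitz}. Together with $\|v\|_t\le\|v\|_{-R}+\int_{-R}^t\|\partial_tv\|_s\,ds$, this gives
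\[
Y(t)\le Cp^{-2}+C\int_{-R}^tY(s)\,ds .
\]
By Gronwall's lemma, $Y\le Cp^{-2}$. For large $p$ this improves the assumed bound. The solution thus extends to $\KK_q$, and \eqref{error} holds.
\end{proof}

Given $(U,\lambda,\epsilon)\in\DD$, rescale the solution by
\begin{equation}\label{rescale}
u'(t,x)=-\frac qb\,u(t/q,x/q).
\end{equation}
Then $u'$ solves \eqref{norm-eq} with the coefficients
\begin{equation}\label{new-coeff}
\lambda'=\frac{\lambda\,b^{p-1}}q,\qquad\epsilon'=\frac\epsilon q .
\end{equation}
Let $U'$ be the Cauchy data of $u'$ on $B_R$ at $t=-R$. We define
\[
\PP(U,\lambda,\epsilon)=(U',\lambda',\epsilon').
\]
From now on $\BB$ carries the topology of $H^1(B_R)\times L^2(B_R)$. In this topology it is compact, by Rellich's theorem.

\begin{proposition}\label{prop:map}
For large $p$, the map $\PP$ has the following properties.
\begin{itemize}
\item[(i)] $\|U'-U_*\|_{\mathcal H}\le Cp^{-1/2}$. In particular $U'\in\BB$.
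\item[(ii)] The functions $q$ and $\Lambda$ are continuous on $\BB$, and $\PP$ is continuous on $\DD$.
\item[(iii)] Let $b'=\lambda'\Lambda(U')$. If $b=2$ then $b'>2$, and if $b=1/2$ then $b'<1/2$.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:approx}(ii), the contribution of $u_a$ to $U'$ is $U_*+O(p^{-1/2})$ in $H^{11}\times H^{10}$. The contribution of $v$ has norm at most $Cp\,Y(-R/q)\le C/p$. Since $u(t)\in\Sy$, this proves (i).

For (ii), fix $p$. Because of the frequency cutoff, $\bar u$ depends continuously on $U$ in every $C^m$ norm on compact sets. The maximum in Lemma~\ref{lem:local} is nondegenerate, so $r_0$, $q$ and $\Lambda$ are continuous. By \eqref{error} and the equation, the solutions are bounded in $C^2(\KK_q)$ uniformly on $\DD$. For two such solutions, \eqref{energy} and Gronwall's lemma bound their difference in $H^1\times L^2$, on the slices of their common domain, by a constant times the distance between the parameters. The $C^2$ bound controls the change of $q$ in \eqref{rescale}. Hence $\PP$ is continuous.

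Finally, by \eqref{new-coeff},
\[
b'=\frac{b^p}q\,\frac{\Lambda(U')}{\Lambda(U)} .
\]
By \eqref{eta}, the values of $M$ for $U$ and $U'$ lie in $[\frac9{10},\frac{11}{10}]$. So \eqref{Lambda} gives $b'\ge(Cp)^{-1}(18/11)^p$ when $b=2$, and $b'\le C(11/18)^p$ when $b=1/2$.
\end{proof}

\section{Behaviour of the solutions near the blow-up time}\label{sec:blowup}

We now follow the iteration \eqref{iteration} for infinitely many steps. The argument has two parts.
\begin{itemize}
\item[\textbf{(1)}] In Subsection~\ref{sub:orbits} we select orbits that never leave $\DD$, and show that they correspond to solutions that blow up at the vertex of $\KK$.
\item[\textbf{(2)}] In Subsection~\ref{sub:proofs} we return to \eqref{DWE} and prove Theorems~\ref{main} and \ref{second}.
\end{itemize}

\subsection{Orbits that remain admissible}\label{sub:orbits}

\begin{lemma}\label{lem:shoot}
Let $\vartheta\mapsto(U_0,\lambda_0,\epsilon_0)\in\BB\times(0,\infty)\times[0,p^{-5}]$ be continuous on a compact interval. Assume that $b_0=\lambda_0\Lambda(U_0)$ is at most $1/2$ at one endpoint and at least $2$ at the other. Then, for some $\vartheta$, the orbit \eqref{iteration} is defined and lies in $\DD$ for all $j\ge0$.
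\end{lemma}

\begin{proof}
There is a compact subinterval on which $b_0\in[1/2,2]$, with the values $1/2$ and $2$ at its endpoints. On this subinterval the first iterate is defined. By Proposition~\ref{prop:map}, it again satisfies the hypotheses of the lemma. Repeating the argument, we obtain a decreasing sequence of compact intervals. Any point of their intersection has the required property.
\end{proof}

\begin{proposition}\label{prop:blowup}
Assume that the orbit of $(U_0,\lambda_0,\epsilon_0)$ lies in $\DD$ for all $j$. Then the corresponding solution $u^{(0)}$ of \eqref{norm-eq} exists and is $C^2$ in $\KK\cap\{-R\le t<0\}$. It satisfies
\[
0<\limsup_{t\uparrow0}\,|t|^{\frac1{p-1}}\|\partial_tu^{(0)}(t)\|_{L^\infty(B_{|t|})}<\infty,\qquad
\limsup_{t\uparrow0}\,\|\nabla_x^3\partial_tu^{(0)}(t)\|_{L^2(B_{|t|})}=\infty .
\]
\end{proposition}

\begin{proof}
Let $u^{(j)}$, $b_j$, $q_j$ be the solution and the parameters at the $j$-th step. Set
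\[
A_j=b_0\cdots b_{j-1},\qquad L_j=(q_0\cdots q_{j-1})^{-1},\qquad A_0=L_0=1 .
\]
By \eqref{rescale}, the formula
\begin{equation}\label{glue}
u^{(0)}(t,x)=(-1)^jA_jL_j\,u^{(j)}(t/L_j,x/L_j),\qquad-RL_j\le t\le-RL_{j+1},
\end{equation}
defines pieces whose Cauchy data match. Since $L_j\to0$, they form a solution in $\KK\cap\{-R\le t<0\}$.

By \eqref{new-coeff}, $\lambda_j=\lambda_0A_j^{p-1}L_j$. On $\DD$, the coefficient $\lambda$ stays between two positive constants depending only on $p$. Therefore
\begin{equation}\label{Aj}
C_p^{-1}L_j^{-\frac1{p-1}}\le A_j\le C_pL_j^{-\frac1{p-1}} .
\end{equation}
By Proposition~\ref{prop:exact}, $|\partial_tu^{(0)}|\le CA_j$ on the $j$-th piece. This gives the upper bound.

For $j\ge1$, the function $\partial_tu^{(j)}(-R)$ is within $Cp^{-1/2}$ of $\Psi(-R)$ in $H^{10}(B_R)$. The analytic function $\Phi$ is nonzero and vanishes to fourth order at the origin, so $\nabla^3\Phi\not\equiv0$ on $B_R$. At the times $t_j=-RL_j$, formula \eqref{glue} then yields
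\[
\|\partial_tu^{(0)}(t_j)\|_{L^\infty(B_{|t_j|})}\ge C^{-1}A_j,\qquad\|\nabla_x^3\partial_tu^{(0)}(t_j)\|_{L^2(B_{|t_j|})}\ge C^{-1}A_j .
\]
Here we used that the $L^2$ norm of third derivatives is invariant under dilations of $\R^6$. The conclusion follows from \eqref{Aj}.
\end{proof}

\subsection{Proof of the main results}\label{sub:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $x_0=0$, and write $x=(x',x'')\in\R^6\times\R^{n-6}$. Let $T$ be so small that $B(0,4T)\subset\Omega$, that $k\equiv\bar k$ on this ball, and that
\[
L:=T/R\le1,\qquad\epsilon_0:=2\bar k\kappa L\le p^{-5}.
\]
Apply Lemma~\ref{lem:shoot} with $U_0=U_*$, with this $\epsilon_0$, and with $\lambda_0$ ranging over $[\frac1{2\Lambda(U_*)},\frac2{\Lambda(U_*)}]$. We obtain a value $\lambda_0$ and a solution $u^{(0)}$ as in Proposition~\ref{prop:blowup}.

Define $A>0$ by $2\bar kA^{p-1}L=\lambda_0$. Then
\[
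\tilde u(t,x)=AL\,u^{(0)}(t/L-R,\ x'/L)
\]
solves \eqref{DWE}, with $k=\bar k$, in $\{|x'|\le T-t,\ 0\le t<T\}$. Fix $\psi\in C_c^\infty(B(0,4R))$ such that $\psi(x)=\Psi(-R,x')$ for $|x'|\le R$, $|x''|\le2R$. Set
\[
u_0(x)=AL\,\psi(x/L),\qquad u_1(x)=A\,\psi(x/L).
\]
These data agree with those of $\tilde u$ on $\{|x'|\le T,\ |x''|\le2T\}$. By Lemma~\ref{lem:unique}, the finite energy solution coincides with $\tilde u$ on
\[
\{|x'|<T-t,\ \ |x''|<T,\ \ t\ge0\}.
\]
Proposition~\ref{prop:blowup} now gives \eqref{rate} and \eqref{H3}. Finally, $A$ is at most a constant times $L^{-1/(p-1)}$. Hence $\|u_0\|_{H^m}+\|u_1\|_{H^{m-1}}=O(L^{m_c-m})$ as $T\to0$, for $m\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
\emph{Proof of (i).} Consider the data in $(H^{11}\cap\Sy)\times(H^{10}\cap\Sy)$ whose distance from $(\Psi,\partial_t\Psi)(-R)$, in $H^{11}(B_{2R})\times H^{10}(B_{2R})$, is less than $\eta_1$. They form a nonempty open set. We keep the data fixed and vary the vertex $T=\vartheta R$ of the cone, with $|\vartheta-1|\le\delta_1$.

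The function $\vartheta^{-1}u(\vartheta(t+R),\vartheta x)$ solves \eqref{norm-eq} with
\[
\lambda_0=\vartheta,\qquad\epsilon_0=0,\qquad U_0=\bigl(\vartheta^{-1}u_0(\vartheta\,\cdot),\,u_1(\vartheta\,\cdot)\bigr).
\]
If $\delta_1$ and $\eta_1$ are small, then $U_0\in\BB$, and $U_0$ depends continuously on $\vartheta$. In $\KK\cap\{t\ge-R\}$, the free wave with data $U_0$ has velocity
\[
\ee^{(\vartheta-1)R}\,\Psi(\vartheta t,\vartheta x)+O(\eta_1).
\]
This velocity differs from $\bar J$ by $O(p^{-3})$, which is the size of $(1-\Pi)\Ext(U_0-U_*)$ in $H^5\times H^4$. By Lemma~\ref{lem:local} and \eqref{eta}, $M$ is the maximum of $|\bar J|$ in $\KK\cap\{t\ge-R\}$. Hence
\[
M=\ee^{(\vartheta-1)R}+O(\eta_1+p^{-3}).
\]
Fix $\delta_1$, and then take $\eta_1$ small in terms of $\delta_1$. Then $M$ is less than $1$ at $\vartheta=1-\delta_1$ and greater than $1$ at $\vartheta=1+\delta_1$, with a gap independent of large $p$. By \eqref{Lambda}, $b_0<1/2$ at the first endpoint and $b_0>2$ at the second. We conclude by Lemma~\ref{lem:shoot}, Proposition~\ref{prop:blowup} and Lemma~\ref{lem:unique}.

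\smallskip
\emph{Proof of (ii).} For $U\in\BB$ choose $\lambda(U)=q^{1/(p-1)}/\Lambda(U)$. Then $b=q^{1/(p-1)}\in[1/2,2]$, and \eqref{new-coeff} gives $\lambda'=\lambda$. By Proposition~\ref{prop:map}, the first component of $\PP(U,\lambda(U),0)$ defines a continuous map of the compact convex set $\BB$ into itself. By Schauder's theorem it has a fixed point.

For this fixed point all the solutions $u^{(j)}$ coincide. Formula \eqref{glue}, with $A_j=b^j$ and $L_j=q^{-j}$ for $j\in\mathbb Z$, defines a solution in $\KK\cap\{t<0\}$ such that
\[
\partial_tu(t/q,x/q)=-b\,\partial_tu(t,x).
\]
Its velocity is nonzero by Proposition~\ref{prop:blowup}. Multiplying this solution by $\lambda^{1/(p-1)}$ turns \eqref{norm-eq} into \eqref{DWE}.
\end{proof}

\end{document}
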